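\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}{Question}
\newcommand{\SR}{\mathsf{SR}}
\newcommand{\one}{\mathbf 1}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle#1|}

\title{Optimal Entanglement Growth after a Local Quench\\ via Approximations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how fast entanglement can grow after a local quench in a quantum spin chain. Consider any nearest-neighbour chain with local dimension $d$ and terms of norm at most one, and any state whose mean energy exceeds the ground energy by $E$. We prove that its entanglement entropy across every cut satisfies
\[
|S(t)-S(0)|\le(4+\ln d)\,(dEt^2)^{1/3}.
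\]
Growth after a local quench is therefore $O(t^{2/3})$, with no assumption on the gap or on the ground state. The previous general bound was linear in $t$. Our bound is tight: in chains of fixed local dimension, joining two ground states by a single bond can create entropy $\Omega(t^{2/3})$. We also show that a local quench can be approximated while increasing Schmidt ranks by a factor of only $\exp(\widetilde O(t^{2/3}))$. The proofs use two methods: approximation at all accuracies, adapted from work of Paraashar and Saurabh \cite{PS26} on Fourier entropy, and differentiation of a moment inequality, which gives the sharp bound.

As an application, a sender with energy $E$ can transmit $O(E^{1/3}t^{2/3})$ bits through an interacting chain in time $t$. The exponent of $t$ is again optimal.
\end{abstract}

\section{Introduction}

The cost of simulating a spin chain by matrix product states depends on the entanglement that its dynamics creates. Let $H=\sum_ih_i$ be a nearest-neighbour Hamiltonian with $\norm{h_i}\le1$, and let $S(t)$ be the entanglement entropy of $e^{-iHt}\psi$ across a fixed bond. It is known \cite{BHV06,EO06,VMV13} that
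\begin{equation}\label{eq:linear}
|S(t)-S(0)|=O(t),
\end{equation}
and this rate is attained after a global quench \cite{SWVC08}.

A global quench supplies an extensive amount of energy. A \emph{local quench} disturbs a ground state in one place, for example by flipping a spin or by joining two half-chains. It supplies only a constant amount of energy, and it is the setting of zero-temperature response functions. In conformal and free-fermion chains the entropy then grows logarithmically \cite{CC07,EP07}. Vidal proposed his simulation method with the expectation that low-energy dynamics is only slightly entangled \cite{Vid04}, and moderate growth after local quenches has been observed in many models \cite{PV08}. For a general chain, as far as we know, nothing better than \eqref{eq:linear} has been proved.

\begin{question}\label{q:quench}
Is entanglement growth after a local quench always sublinear? What is its largest possible rate?
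\end{question}

A closely related question concerns the energy cost of communication. Pendry \cite{Pen83} showed that a single channel of non-interacting particles carries $O(\sqrt{Et})$ bits in time $t$ at energy $E$; see also \cite{CD94}. Landauer \cite{Lan96} argued that such limits depend on the channel, since bits can also be stored in matter and moved.

\begin{question}\label{q:comm}
How much information can be sent through an arbitrary interacting chain in time $t$ with energy $E$?
\end{question}

\subsection{Our results}

We answer both questions. In each case the optimal exponent of $t$ is $2/3$. Logarithms are natural, and implied constants depend only on the local dimension $d$.

\paragraph{Entanglement growth.}
Let $E$ be the mean energy of $\psi$ above the ground energy. Theorem~\ref{thm:growth} gives
\begin{equation}\label{eq:main}
|S(t)-S(0)|\le(4+\ln d)\,(dEt^2)^{1/3}.
\end{equation}
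The chain may be gapless, frustrated and degenerate, and $S(0)$ may be arbitrarily large. A local quench has $E\le8$, so its entropy grows as $O(t^{2/3})$.

\paragraph{A matching lower bound.}
Theorem~\ref{thm:lower} constructs, for every large $t$, two half-chains of fixed local dimension. They are prepared in ground states and joined by one bond. At time $t$ the entropy across that bond is $\Omega(t^{2/3})$. Thus the answer to Question~\ref{q:quench} is $\Theta(t^{2/3})$. A global quench on $O(t)$ sites has $E=O(t)$ and linear growth \cite{SWVC08}, so the exponent of $E$ in \eqref{eq:main} cannot be lowered either.

\paragraph{Bond dimension.}
Theorem~\ref{thm:propagator} approximates $e^{-iHt}$ on low-energy states by an operator of small Schmidt rank. Suppose that the initial state of a local quench is a matrix product state of bond dimension $D$, and that the length of the chain and $1/\varepsilon$ are polynomial in $t$. Then the state at time $t$ is within $\varepsilon$ of a matrix product state of bond dimension
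\begin{equation}\label{eq:bond}
D\cdot\exp\bigl(O(t^{2/3}\ln^{4/3}t)\bigr).
\end{equation}

\paragraph{Communication.}
Theorem~\ref{thm:comm} bounds the information sent through any chain by $O(E^{1/3}t^{2/3})$, even with prior entanglement. It also gives chains that carry $\Omega(t^{2/3})$ bits at constant energy. Hence the square-root law does not extend to interacting chains, but a weaker universal law does.

\paragraph{Analytic ingredients.}
We use two ingredients. The first, modelled on \cite{PS26}, is that approximants at \emph{every} accuracy control Shannon entropy without any dependence on the dimension (Theorem~\ref{thm:approx}). We build the approximants from energy cutoffs. The probability of exceeding energy $2^jE$ is at most $2^{-j}$, while the logarithm of the rank needed below that cutoff grows only like $2^{j/2}$, up to logarithmic factors. The resulting series converges. For unentangled initial states it gives \eqref{eq:main} up to logarithms.

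The second is to bound a moment at the two ends of an interval of exponents and to obtain an entropy by differentiating in the exponent. Here the derivative is the rate $\dot S_i$ at which the entropy across bond $i$ changes. Combining all bonds through the variational principle gives (Theorem~\ref{thm:rates})
\begin{equation}\label{eq:rates}
\sum_i\dot S_i^{\,2}\le16\,dE.
\end{equation}
This removes the logarithms and the assumption on the initial state.

\subsection{Prior work}

Polynomials in a truncated Hamiltonian were introduced by Arad, Kitaev, Landau and Vazirani \cite{AKLV13} to prove an area law. Lemma~\ref{lem:rank} is a form of their rank estimate, and Lemma~\ref{lem:conj} is of the kind proved by Arad, Kuwahara and Landau \cite{AKL16}. We include both proofs. Kuwahara, Alhambra and Anshu \cite{KAA21} used these tools in imaginary time to obtain a thermal area law with exponent $2/3$. The saving in polynomial degree near a spectral edge is familiar from low-energy Hamiltonian simulation \cite{ZS24}.

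The proof of \eqref{eq:rates} resembles the twist argument for Bloch's theorem on persistent currents \cite{LSM61,Wat19}, with modular flows in place of charge rotations. One-sided modular flow is used to vary the energy in \cite{CF20}. In two-dimensional conformal field theory, an inequality of Wall \cite{Wal12} also bounds a squared derivative of the entropy by the energy density.

Our example is a conveyor belt in the spirit of Landauer \cite{Lan96}. A ring of qubits moved by holes was used by Gottesman and Hastings \cite{GH10} to produce highly entangled ground states.

\subsection{Comparison with previous work}

The bound \eqref{eq:linear} and the general bond-dimension estimates of \cite{Osb06,KAA21} do not use the energy, and the latter are exponential in $t$. Garratt and Abanin \cite{GA26} bound the entanglement of low-energy states by thermal entropies. Such bounds depend on the density of states, whereas \eqref{eq:main} does not. Grover \cite{Gro26} bounds R\'enyi entropies of order greater than one in a related setting. Those do not control the von Neumann entropy. In the other direction, Hamiltonian models of computation such as \cite{NW08} can produce polynomial growth, but we know of no earlier matching bounds.

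Our example depends on $t$, is not translation invariant, and has degenerate ground states. We do not decide whether a uniform gap forces slower growth. The bound \eqref{eq:bond} is an existence statement and not an algorithm.

\paragraph{Organization.}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:approx} constructs the approximants. Section~\ref{sec:moment} proves \eqref{eq:rates} and \eqref{eq:main}. Section~\ref{sec:lower} proves the lower bound, and Section~\ref{sec:comm} treats communication.

\section{Preliminaries}\label{sec:prelim}

A \emph{chain} consists of $n$ sites of dimension $d$ and a Hamiltonian $H=\sum_{i=1}^{n-1}h_i$. The Hermitian term $h_i$ acts on \emph{bond} $i$, that is, on sites $i$ and $i+1$, and $\norm{h_i}\le1$. Let $E_0$ be the ground energy. The \emph{excess energy} of a unit vector is $E(\psi)=\bra\psi H\ket\psi-E_0$. We write $\psi(t)=e^{-iHt}\psi$, and $\Pi_E$ for the spectral projection $\one[H\le E_0+E]$.

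\paragraph{Entanglement.}
Across bond $i$, a unit vector has a Schmidt decomposition $\psi=\sum_k\sqrt{\lambda_k}\,e_k\otimes f_k$ with $\lambda_1\ge\lambda_2\ge\dots>0$. Its entropy is $S_i(\psi)=-\sum_k\lambda_k\ln\lambda_k$. We allow a finite-dimensional ancilla at each end of the chain, on which $H$ acts trivially. For $i\le0$ and $i\ge n$, let $S_i$ be the entropy of the left and of the right ancilla, respectively. By subadditivity,
\begin{equation}\label{eq:lip}
|S_i-S_{i+1}|\le\ln d\qquad(i\in\mathbb Z).
\end{equation}
For an operator $P$, let $\SR_i(P)$ be the least number of product operators across bond $i$ whose sum is $P$. Moving the cut by one site multiplies this number by at most $d^2$.

\begin{fact}\label{fact:tail}
If $\psi$ is within distance $\sqrt\delta$ of a vector of Schmidt rank at most $D$, then $\sum_{k>D}\lambda_k\le\delta$. If $\sum_{k>D}\lambda_k\le\delta$ at every bond, then $\psi$ is within distance $\sqrt{2n\delta}$ of a matrix product state of bond dimension $D$ \cite{VC06}.
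\end{fact}

\paragraph{Local quenches.}
We call $(H,\psi)$ a \emph{local quench} if $\psi$ is a ground state of a chain $H'$ that differs from $H$ in at most two terms. This includes joining two half-chains, where $H'=H-h_c$. It also includes applying a single-site unitary $O$ to a ground state, where $H'=OHO^\dagger$. Since $\norm{H-H'}\le4$, we have $E(\psi)\le8$.

\begin{lemma}\label{lem:conj}
Let $G$ be a chain Hamiltonian, up to an additive constant, and let $V$ be a sum of $k$ nearest-neighbour terms of norm at most one. For $\gamma=1/12$,
\[
\norm{e^{\gamma(G+V)}e^{-\gamma G}}\le e^{2\gamma k}.
\]
Consequently, every local quench satisfies $\norm{(1-\Pi_E)\psi}\le e^{1-E/12}$.
\end{lemma}
\begin{proof}
Let $h$ be a term of $V$. A commutator of $h$ with $q$ terms of $G$ is supported on at most $q+2$ consecutive sites, which meet at most $q+3$ bonds. Hence $\norm{\mathrm{ad}_G^r(h)}\le2^r\prod_{q<r}(q+3)\le6^rr!$, and $\norm{e^{sG}he^{-sG}}\le2$ for $0\le s\le\gamma$. The operator $M(s)=e^{s(G+V)}e^{-sG}$ satisfies $M'(s)=M(s)e^{sG}Ve^{-sG}$. Gronwall's inequality gives the first claim.

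For the second, take $G=H'$ and $k=4$. The ground energy of $H'$ is at most $E_0+4$. Thus $\norm{e^{\gamma(H-E_0)}\psi}\le e^{12\gamma}=e$.
\end{proof}

\section{Approximants}\label{sec:approx}

The following is the shell argument of \cite[Theorem 3.1]{PS26}, with Schmidt rank in place of spectral norm.

\begin{theorem}\label{thm:approx}
Let $\psi$ be a bipartite unit vector. Suppose that for every $j\ge1$ there is a vector $\psi_j$ of Schmidt rank at most $D_j$, where $D_j\ge1$, with $\norm{\psi-\psi_j}^2\le2^{-j}$. Then
\[
S(\psi)\le\ln2+4\sum_{j\ge1}2^{-j}\ln D_j .
\]
\end{theorem}
\begin{proof}
Put the index $k$ in shell $j$ if $j$ is the least integer with $k\le D_j$. By Fact~\ref{fact:tail}, every Schmidt index lies in a shell, and the weight $\mu_j$ of shell $j$ is at most $2^{1-j}$. Comparison with the probability distribution $1/(k(k+1))$ gives
\[
S(\psi)\le\sum_k\lambda_k\ln\bigl(k(k+1)\bigr)\le\ln2+2\sum_j\mu_j\ln D_j.\qedhere
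\]
\end{proof}

To construct approximants we need two lemmas. The first says that $e^{-ixt}$ has low degree near the edge of an interval.

\begin{lemma}\label{lem:poly}
Let $t\ge1$, and let $r\ge1$ be an integer with $\ln(tW)\le r\le W$. There is a polynomial $p$ of degree $O(t\sqrt{rW})$ such that $|p|\le2$ on $[0,W]$ and $|p(x)-e^{-ixt}|\le2^{1-r}$ on $[0,r/6]$.
\end{lemma}
\begin{proof}
Let $q(x)=e^{-x}\sum_{k<r}x^k/k!$. For $x\ge0$ we have $0\le q(x)\le1$. On $[0,r/6]$ we have $1-q(x)\le x^r/r!\le2^{-r}$. It therefore suffices to approximate $\Theta(x)=e^{-ixt}q(x)$ within $2^{-r}$ on $[0,W]$.

Put $\eta=\sqrt{r/W}/t\le1$. For $|\operatorname{Im}z|\le\eta$, write $\sqrt W\sin(z/2)=u+iv$, so that $|v|\le\sqrt W\eta=\sqrt r/t$. Let $x=(u+iv)^2$. Since $\sum_{k<r}|x|^k/k!\le2^re^{|x|/2}$,
\[
|\Theta(x)|\le2^r\exp\bigl(-\tfrac12u^2+\tfrac32v^2+2t|uv|\bigr)
\le2^r\exp\bigl(\tfrac32v^2+2t^2v^2\bigr)\le e^{5r}.
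\]
The even, $2\pi$-periodic entire function $\Theta(W\sin^2(z/2))$ thus has Fourier coefficients bounded by $e^{5r-\eta|k|}$. Truncate its Fourier series at $m=\lceil8r/\eta\rceil$. The result is a polynomial of degree $m$ in $x=W(1-\cos z)/2$. Since $1/\eta\le tW\le e^r$, the error is at most $2e^{5r-\eta m}/\eta\le2e^{-2r}\le2^{-r}$.
\end{proof}

\begin{lemma}[cf.\ \cite{AKLV13}]\label{lem:rank}
Let $I$ be a set of $\ell$ consecutive bonds containing $c$. Let $Y=Y_-+Y_++\sum_{i\in I}h_i$, where $Y_-$ acts to the left of all these bonds and $Y_+$ to their right. Every polynomial $p$ of degree $m$ satisfies
\[
\SR_c(p(Y))\le\bigl(d(m+1)\bigr)^{2\ell+2m/\ell+2}.
\]
\end{lemma}
\begin{proof}
Expand $p(Y_-+Y_++\sum_iz_ih_i)=\sum_{\mathbf k}z^{\mathbf k}P_{\mathbf k}$. There are at most $(m+1)^\ell$ multi-indices, and $p(Y)=\sum_{\mathbf k}P_{\mathbf k}$. Fix $\mathbf k$, and choose $i$ with $k:=k_i\le m/\ell$.

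Let the other $z_j$ range over the $(m+1)$st roots of unity. This expresses $P_{\mathbf k}$ as a linear combination of $(m+1)^{\ell-1}$ operators. Each is the coefficient of $z_i^k$ in some $p(Z_-+Z_++z_ih_i)$, where $Z_-$ and $Z_+$ act on opposite sides of bond $i$. Such a coefficient is a combination of words in which $k$ copies of $h_i$ separate $k+1$ factors $Z_-^aZ_+^{a'}$, with $0\le a,a'\le m$. Since $\SR_i(h_i)\le d^2$, its rank across bond $i$ is at most $(m+1)^{2k+2}d^{2k}$. Moving the cut to $c$ costs at most $d^{2\ell}$. Multiplying these factors proves the claim.
\end{proof}

For $B,t\ge1$, put
\[
\Phi(B,t)=\bigl((Bt^2)^{1/3}+(Bt)^{1/2}\bigr)\ln(2Bt).
\]

\begin{theorem}\label{thm:propagator}
Let $E,t\ge1$ and $0<\varepsilon<1$, and put $B=E+\ln(t/\varepsilon)$. For every chain and every bond $c$, there is an operator $P$ with
\[
\norm P\le2,\qquad\norm{(P-e^{-iHt})\Pi_E}\le\varepsilon,\qquad\ln\SR_c(P)=O(\Phi(B,t)).
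\]
\end{theorem}
\begin{proof}
Let $\ell=\lceil(Bt^2)^{1/3}+(Bt)^{1/2}\rceil$. We may lengthen the chain by uncoupled sites, since compressing $P$ to a fixed state of those sites preserves all three conclusions. Write
\[
H=H_-+H_0+H_++V.
\]
Here $H_0$ consists of $\ell$ consecutive terms including $h_c$, the operator $V$ consists of the two neighbouring terms, and $H_\pm$ are the remaining parts. Shift $H_-$, $H_0$ and $H_+$ so that each has least eigenvalue zero. This changes $e^{-iHt}$ only by a phase. Put $G=H-V\ge0$, and note that $|E_0|\le2$.

Let $b=2E+24\ln(400t/\varepsilon)$, and truncate the outer parts:
\[
\widetilde H=\min(H_-,b)+H_0+\min(H_+,b)+V.
\]
The difference $H-\widetilde H$ commutes with $G$ and lies between $0$ and $G\,\one[G>b]$. By Lemma~\ref{lem:conj},
\begin{align*}
\norm{(H-\widetilde H)\Pi_E}
&\le\Bigl(\sup_{x>b}xe^{-\gamma x}\Bigr)\norm{e^{\gamma G}e^{-\gamma H}}\,e^{\gamma(E+2)}\\
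&\le40e^{(2E-b)/24}=\frac{\varepsilon}{10t}=:\delta .
\end{align*}
Duhamel's formula gives $\norm{(e^{-i\widetilde Ht}-e^{-iHt})\Pi_E}\le t\delta$. Moreover, for $Q=\one[\widetilde H>E+3]$,
\[
Q\Pi_E=\int_0^\infty Qe^{-s\widetilde H}(\widetilde H-H)e^{sH}\Pi_E\,ds,
\qquad\text{so}\qquad\norm{Q\Pi_E}\le\delta .
\]

Let $r=\lceil C_0B\rceil$ and $W=2b+2\ell+4+r$. The spectrum of $\widetilde H+2$ lies in $[0,W]$. For a large absolute constant $C_0$ we have $r\ge6(E+5)$, $r\ge\ln(tW)$ and $2^{1-r}\le\varepsilon/2$. Take $p$ from Lemma~\ref{lem:poly}, and set $P=e^{2it}p(\widetilde H+2)$. Then $\norm P\le2$, and
\[
\norm{(P-e^{-iHt})\Pi_E}\le\varepsilon/2+3\delta+t\delta\le\varepsilon .
\]
The degree of $p$ is $m=O(t\sqrt{B(B+\ell)})$. Our choice of $\ell$ gives $m/\ell=O(\ell)$. Lemma~\ref{lem:rank} now gives the bound on the rank.
\end{proof}

As an application, we bound both the entropy and the tail of the Schmidt spectrum.

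\begin{theorem}\label{thm:tails}
Let $t\ge1$.
\begin{enumerate}
\item If $\psi$ is a product across bond $c$ and $E(\psi)\le E$, where $1\le E\le t$, then
\[
S_c(\psi(t))=O\bigl(((E+\ln t)\,t^2)^{1/3}\ln(2t)\bigr).
\]
\item If $(H,\psi)$ is a local quench and $\psi$ has Schmidt rank $D$ across bond $c$, then for $0<\varepsilon<1$ the vector $\psi(t)$ is within $\varepsilon$ of a vector of Schmidt rank $D\exp\bigl(O(\Phi(1+\ln(t/\varepsilon),t))\bigr)$.
\end{enumerate}
\end{theorem}
\begin{proof}
The operator $P$ of Theorem~\ref{thm:propagator}, with parameters $E'$ and $\varepsilon'$, satisfies
\[
\norm{\psi(t)-P\psi}\le\varepsilon'+3\norm{(1-\Pi_{E'})\psi}.
\]
For the first claim, take $E'=36\cdot2^jE$ and $\varepsilon'=2^{-j/2}/2$. By Markov's inequality the error is at most $2^{-j/2}$. Put $B=E+\ln t\le2t$. The Schmidt rank $D_j$ of $P\psi$ satisfies
\[
\ln D_j=O(\Phi(2^jB,t))=O\bigl(2^{j/2}(j+\ln(2t))(Bt^2)^{1/3}\bigr).
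\]
Now apply Theorem~\ref{thm:approx}. For the second claim, take $\varepsilon'=\varepsilon/2$ and $E'=12\ln(6e/\varepsilon)$, and use Lemma~\ref{lem:conj}.
\end{proof}

Applying the second claim at every bond with accuracy $\varepsilon/\sqrt{2n}$, and then Fact~\ref{fact:tail}, gives \eqref{eq:bond}.

\section{Moment Inequality}\label{sec:moment}

Fix a bond $i$ and a Schmidt decomposition $\psi=\sum_k\sqrt{\lambda_k}\,e_k\otimes f_k$ across it. Put
\[
m_{jk}=\langle e_j\otimes f_j,\;h_i\,(e_k\otimes f_k)\rangle .
\]

\begin{lemma}\label{lem:moment}
For $-1/2\le r\le1/2$, we have $\sum_{j,k}\lambda_j^{1/2-r}\lambda_k^{1/2+r}|m_{jk}|\le d$.
\end{lemma}
\begin{proof}
The sum is convex in $r$, and it is even because $|m_{jk}|=|m_{kj}|$. So it suffices to treat $r=1/2$. Write $h_i=\sum_{a,b}E_{ab}\otimes h_{ab}$, where $E_{ab}=\ket a\bra b$ acts on site $i$. We have $\sum_{a,b}E_{ab}^\dagger E_{ab}=d$ and $\sum_{a,b}h_{ab}^\dagger h_{ab}=\sum_b\bra bh_i^2\ket b\le d$. Two applications of Cauchy--Schwarz give, for every $k$,
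\[
\sum_j|m_{jk}|\le\sum_{a,b}\norm{E_{ab}e_k}\,\norm{h_{ab}f_k}\le d .
\]
Multiply by $\lambda_k$ and sum over $k$.
\end{proof}

We now differentiate in the exponent to obtain a bound on entropy rates.

\begin{theorem}\label{thm:rates}
For every chain and every unit vector $\psi$, the functions $S_i(\psi(t))$ are continuous. Outside a discrete set of times they are continuously differentiable and satisfy
\[
\sum_i\dot S_i^{\,2}\le16\,d\,E(\psi).
\]
\end{theorem}
\begin{proof}
The reduced density matrix $\rho_i(t)$ to the left of bond $i$ is real analytic in $t$. Its eigenvalues can therefore be chosen analytic, and each either vanishes identically or has isolated zeros. Discard these isolated times. Fix any other time and call the state $\psi$; its excess energy is unchanged.

Let $\Lambda$ equal $\ln\rho_i$ on the support of $\rho_i$ and zero on its kernel. Then $\dot S_i=-\operatorname{tr}(\dot\rho_i\Lambda)=-i\bra\psi[H,\Lambda]\ket\psi$. Terms to the right of the bond commute with $\Lambda$. Terms to its left contribute zero because $[\Lambda,\rho_i]=0$. With $\delta_{jk}=\ln(\lambda_k/\lambda_j)$, we obtain
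\[
\dot S_i=-i\sum_{j,k}\sqrt{\lambda_j\lambda_k}\,m_{jk}\,\delta_{jk}.
\]
Consider the unitary $u_i(s)=e^{is\Lambda}$, which acts to the left of the bond, and the real function
\[
g_i(s)=\langle u_i(s)\psi,\;h_i\,u_i(s)\psi\rangle=\sum_{j,k}\sqrt{\lambda_j\lambda_k}\,m_{jk}\,e^{is\delta_{jk}}.
\]
We have $g_i'(0)=-\dot S_i$. Since $\delta^2\le8\cosh(\delta/2)$, Lemma~\ref{lem:moment} at $r=\pm1/2$ gives $|g_i''|\le8d$. Hence
\begin{equation}\label{eq:taylor}
g_i(s)\le\bra\psi h_i\ket\psi-s\dot S_i+4ds^2 .
\end{equation}

Choose $s_i=\dot S_i/(8d)$ and write $u_i=u_i(s_i)$. We apply all these unitaries together:
\[
\psi'=u_1u_2\cdots u_{n-1}\psi .
\]
We claim that $\bra{\psi'}h_i\ket{\psi'}=g_i(s_i)$ for every $i$. By the Schmidt decomposition, $u_j\psi=v_j\psi$ for a unitary $v_j$ acting to the \emph{right} of bond $j$. This unitary commutes with $u_1,\dots,u_j$. Replacing $u_{n-1},u_{n-2},\dots,u_{i+1}$ in turn gives
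\[
\psi'=(v_{n-1}\cdots v_{i+1})(u_1\cdots u_{i-1})\,u_i\psi .
\]
Neither bracket acts on site $i$ or site $i+1$. Both therefore commute with $h_i$, which proves the claim.

Finally, the variational principle and \eqref{eq:taylor} give
\[
E_0\le\bra{\psi'}H\ket{\psi'}=\sum_ig_i(s_i)\le\bra\psi H\ket\psi-\frac1{16d}\sum_i\dot S_i^{\,2}.\qedhere
\]
\end{proof}

The rates cannot all be large, while entropies at nearby bonds are close. Balancing these two facts gives our main bound.

\begin{theorem}\label{thm:growth}
For every chain, every bond $c$, every $t\ge0$, and every unit vector with $E(\psi)\le E$,
\[
|S_c(\psi(t))-S_c(\psi)|\le(4+\ln d)\,(dEt^2)^{1/3}.
\]
In particular, the change after a local quench is $O(t^{2/3})$.
\end{theorem}
\begin{proof}
Let $\bar S$ be the average of $S_c,\dots,S_{c+\ell-1}$. Recall that $S_i$ is constant in time for $i\ge n$. By \eqref{eq:lip}, $|\bar S-S_c|\le\frac12(\ell-1)\ln d$. By Theorem~\ref{thm:rates} and Cauchy--Schwarz, $|d\bar S/dt|\le4\sqrt{dE/\ell}$. Therefore
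\begin{equation}\label{eq:window}
|S_c(\psi(t))-S_c(\psi)|\le4t\sqrt{dE/\ell}+(\ell-1)\ln d .
\end{equation}
Take $\ell=\max\{1,\lceil(dEt^2)^{1/3}\rceil\}$.
\end{proof}

\section{A Matching Lower Bound}\label{sec:lower}

\begin{theorem}\label{thm:lower}
There are constants $d$ and $\alpha>0$ with the following property. For every sufficiently large $t$, there are a chain $H$ of local dimension $d$, a bond $c$, and a ground state $\psi$ of $H-h_c$ that is a product across $c$, such that
\[
S_c(e^{-iHt}\psi)\ge\alpha\,t^{2/3}.
\]
\end{theorem}

The idea is to place about $2L$ qubits on a ring of $2L$ sites, where they cannot overtake one another. A uniform force of order $L^{-2}$ acts on each qubit. Turning this belt by a quarter of a revolution takes time $O(L^{3/2})$ and only constant energy. It carries $\Omega(L)$ halves of Bell pairs across the cut. A uniform force around a ring has no single-valued potential, so the sites also record winding numbers.

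\begin{proof}
Let $L$ be a large multiple of $20$, and fix
\[
f=10^6,\qquad R=400,\qquad U=2fR,\qquad\mu=2\cos(\pi/100),\qquad F=f/L^2 .
\]
All asymptotic estimates refer to $L\to\infty$.

\paragraph{The Hamiltonian.}
The ring has sites $x=1,\dots,2L$. Its left half is $[1,L]$ and its right half is $[L+1,2L]$. Each site has basis $\ket{\sigma,w}$, where $\sigma\in\{\circ,0,1,0^*,1^*\}$ and $w\in\{-R,\dots,R\}$. The symbol $\circ$ is a hole. The other symbols are particles, which carry a data qubit and may be marked by a star. We call $w$ the label. Let $n_x$ and $m_x$ indicate a particle and a marked particle at $x$. Identify site $2L+1$ with site $1$, with the convention $w_{2L+1}=w_1-1$.

Define a partial isometry $T_x$ on sites $x,x+1$ by
\[
T_x:\ \ket{\sigma,w}\,\ket{\circ,w-m}\longmapsto\ket{\circ,w}\,\ket{\sigma,w}\qquad(\sigma\ne\circ),
\]
where $m=1$ if $\sigma$ is marked and $m=0$ otherwise. It is zero on all other basis states, and also when a label would leave its range. Let
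\[
H_{\rm ring}=\sum_{x=1}^{2L}\Bigl(-T_x-T_x^\dagger+U\,\one[w_{x+1}\ne w_x-m_x]+\mu(1-n_x)-Fn_x(x+2Lw_x)\Bigr).
\]
Obtain $H'$ by deleting the two-site terms for $x=L$ and $x=2L$, and adding $U\one[w_1\ne0]+U\one[w_{L+1}\ne0]$. In $H'$ the two halves do not interact.

Fold the ring into a chain by pairing $x$ with $L+1-x$ in the left half, and $L+x$ with $2L+1-x$ in the right half. Place the two folded halves so that the ring sites $1,L,L+1,2L$ adjoin the central bond $c$. The local dimension is $(5(2R+1))^2$. Both Hamiltonians are nearest-neighbour, all their terms have norm at most a constant $C_1$, and $H_{\rm ring}-H'$ is a single term on bond $c$. We normalize at the end.

\paragraph{The initial state.}
On either half, let $H_*$ be the Hamiltonian of hard-core particles without data, marks or labels. It has hopping amplitude $-1$ and diagonal part $\sum_x(\mu(1-n_x)-Fxn_x)$.

We first show that the corresponding half of $H'$ is bounded below by the ground energy of $H_*$. Its diagonal part exceeds that of $H_*$ by the penalties minus $2LF\sum_xn_xw_x$. This difference is nonnegative. Indeed, if no penalty applies then all $w_x\le0$, and otherwise $U=2L^2FR$ suffices. Now, given a vector, replace its component on each occupation pattern by the norm of that component. Since each $T_x$ is a partial isometry, the hopping energy of the new vector under $H_*$ is at most that of the original vector. This proves the bound.

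By the Jordan--Wigner transformation, $H_*$ describes free fermionic holes, up to a constant. The one-hole matrix has hopping $-1$ and diagonal $\mu+Fx$. Its eigenvalues are within $2f/L$ of $\mu-2\cos(\pi k/(L+1))$, for $1\le k\le L$. Filling the negative levels gives a ground state with $L/100+O(1)$ holes. It is a Slater determinant with real orbitals. Since $Fx\ge0$, its mean hopping energy is at most $-\mu$ times the number of holes.

Take this state on each half, and number the particles $1,\dots,N$ in order of position. Mark particle $N$. Give label $0$ to all sites up to and including that particle, and label $-1$ to the remaining sites. For \emph{any} state of the data qubits, this vector attains the lower bound above, so it is a ground state of $H'$. Put particles $j$ and $j+L/2$ in a Bell pair for each $j$ with $0.15L<j\le0.35L$, and put all other data in the state $\ket0$. All paired particles are in the left half. The resulting ground state $\psi$ is a product across $c$. The total number of holes is
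\[
M=2L-N=L/50+O(1).
\]

\paragraph{Reduction to a belt.}
Let $\mathcal Y$ be the set of integer vectors $y$ with $y_1<\dots<y_N<y_1+2L$. Given $y\in\mathcal Y$, place particle $j$ at $y_j$ modulo $2L$, mark particle $N$, and set
\[
w_x=\lfloor(y_N-x)/2L\rfloor .
\]
Call $y$ \emph{admissible} if these labels are in range. Distinct admissible vectors give distinct configurations, and none incurs a penalty. If particle $j$ is at site $x$, then $y_j=x+2Lw_x$. The operators $T_x$ and $T_x^\dagger$ change one $y_j$ by $\pm1$, and the data move with the particles. The initial state is supported on vectors with $1\le y_1$ and $y_N\le2L$.

On $\ell^2(\mathcal Y)$, let $T^{(j)}$ increase $y_j$ by one when the result lies in $\mathcal Y$, and be zero otherwise. Put
\[
T=\sum_jT^{(j)},\qquad K=-(T+T^\dagger),\qquad J=i(T-T^\dagger),\qquad X=\sum_j(y_j-j).
\]
The span of the admissible configurations is invariant under $H_{\rm ring}$. On it, $H_{\rm ring}$ is the compression of $K-FX$, up to a constant, and it acts trivially on the data. We therefore regard $\psi$ as a vector in $\ell^2(\mathcal Y)$.

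Each row and column of $T$ has at most $M$ nonzero entries, so $\norm T\le M$. The sequence $y_j-j$ is nondecreasing and varies by at most $M$. Hence
\begin{equation}\label{eq:rigid}
|y_j-j-X/N|\le M .
\end{equation}

\paragraph{Motion of the belt.}
We first study the uncompressed evolution $\phi(s)=e^{-is(K-FX)}\psi$. For $j\ne k$, the operators $T^{(j)}$ and $T^{(k)\dagger}$ commute. The projections $T^{(j)\dagger}T^{(j)}$ and $T^{(j)}T^{(j)\dagger}$ indicate a nonempty gap after and before particle $j$. Their sums over $j$ agree, so $[T,T^\dagger]=0$. Also $[X,T]=T$. In the Heisenberg picture it follows that $T(s)=e^{-iFs}T$ and $X'(s)=J(s)$. Thus
\begin{equation}\label{eq:motion}
J(s)=J\cos Fs-K\sin Fs,\qquad X(s)=X+J\,\frac{\sin Fs}F-K\,\frac{1-\cos Fs}F .
\end{equation}

Let $\kappa=-\bra\psi K\ket\psi$. Hops across the cut have mean zero in $\psi$, so $\kappa\ge\mu M$ and $N/\kappa\le51$. Since the orbitals are real, $\bra\psi J\ket\psi=0$.

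In a Slater determinant with one-particle projection $p$, a one-body operator $a$ has variance $\operatorname{tr}(pa(1-p)a)\le\norm a^2\operatorname{tr}p$. The parts of $J$ and $K$ inside the halves are one-body operators with $\norm a\le2$. The parts that cross the cut have norm at most $4$. Therefore
\[
\norm{J\psi},\ \norm{(K+\kappa)\psi}\le2\sqrt M+4\le\tfrac12\sqrt L .
\]

Let $\tau$ be the least positive solution of $\kappa(1-\cos F\tau)=FNL/2$. Then $\tau^2=(1+o(1))NL/(\kappa F)$, and so
\begin{equation}\label{eq:tau}
\tau\le8L^{3/2}/\sqrt f .
\end{equation}
On the support of $\psi$ we have $0\le X\le NM$. Hence \eqref{eq:motion} gives
\[
\norm{(X/N-L/2)\,\phi(\tau)}\le M+\frac{\tau\sqrt L}{2N}+\frac{L^{3/2}}{4\kappa}\le\frac L{40}.
\]
Let $\mathcal G$ be the event $|X/N-L/2|\le L/10$. By Chebyshev's inequality, $\mathcal G$ has probability at least $15/16$ in $\phi(\tau)$. Equation \eqref{eq:motion} also gives
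\begin{equation}\label{eq:current}
\norm{J\phi(s)}\le\tfrac12\sqrt L+2MF\tau\le\sqrt{fL}\qquad(0\le s\le\tau).
\end{equation}

\paragraph{Finite labels.}
Fix a smooth function $\chi_0\colon\mathbb R\to[0,1]$ that equals one on $[-\frac12,\frac12]$, vanishes outside $[-1,1]$, and has $|\chi_0'|\le4$. Put $\chi(X)=\chi_0(X/RL^2)$. By \eqref{eq:rigid}, every $y$ with $|X|\le RL^2+1$ has labels of size at most $R/2+3$, and so is admissible. Thus the compression of $K-FX$ agrees with $K-FX$ on the range of $\chi(X)$. Also $\chi(X)\psi=\psi$.

Since $T\chi(X)=\chi(X-1)T$ and $\norm T\le M$, Taylor's formula gives
\[
[K,\chi(X)]=-i\chi'(X)J+O(L^{-3})
\]
in operator norm. Let $\psi(\tau)$ be the state evolved under the compression. Duhamel's formula, \eqref{eq:tau} and \eqref{eq:current} give
\[
\norm{\psi(\tau)-\chi(X)\phi(\tau)}\le\tau\Bigl(\frac{4\sqrt{fL}}{RL^2}+O(L^{-3})\Bigr)\le\frac{32}R+o(1)\le\frac1{10}.
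\]
We have $\chi(X)=1$ on $\mathcal G$. Hence $\mathcal G$ has probability at least $(\sqrt{15/16}-1/10)^2\ge1/2$ in $\psi(\tau)$.

\paragraph{Entanglement.}
On $\mathcal G$, equation \eqref{eq:rigid} gives
\begin{equation}\label{eq:shift}
|y_j-j-L/2|\le L/8\qquad\text{for all }j .
\end{equation}
For $0.15L<j\le0.35L$, particle $j$ is then in the left half, and particle $j+L/2$ is in the right half. Measure the occupation, mark and label of every site. This determines $y$ and does not disturb the data. It is a local measurement, so it does not increase the entanglement entropy on average. With probability at least $1/2$, it leaves $L/5$ Bell pairs across the cut. Therefore
\[
S_c(\psi(\tau))\ge\frac{L\ln2}{10}.
\]

Given $t$, choose the largest admissible value of $L$ with $8C_1L^{3/2}/\sqrt f\le t$, so that $L=\Omega(t^{2/3})$. Set $H=(\tau/t)H_{\rm ring}$. Its terms have norm at most one, and its evolution for time $t$ produces $\psi(\tau)$, up to a phase.
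\end{proof}

The same growth follows from flipping a single spin in a ground state. Add a switch qubit to the site on the left of bond $c$, and use the Hamiltonian
\begin{equation}\label{eq:switch}
\tfrac12\bigl(H-h_c+\ket1\bra1\otimes(h_c+1)\bigr).
\end{equation}
Since $h_c+1\ge0$, the vector $\ket0\otimes\psi$ is a ground state. After the switch is flipped, it evolves under $H/2$, up to a phase.

The exponent in \eqref{eq:bond} is also optimal. The chain above has $L$ sites and entropy $\Omega(L)$. By Fannes' inequality, an approximation with sufficiently small constant error needs Schmidt rank $\exp(\Omega(t^{2/3}))$.

\section{Application to Communication}\label{sec:comm}

Alice holds the left ancilla and the sites up to $c$. Bob holds the remaining sites and the right ancilla. They start in any state that is independent of a random message known to Alice. While the chain evolves, Alice applies finitely many operations to her part, at times of her choice. At time $t$, Bob measures his part. The protocol \emph{uses energy $E$} if the excess energy of the chain, averaged over messages, never exceeds $E$.

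\begin{theorem}\label{thm:comm}
In every protocol that uses energy $E$, the mutual information between the message and Bob's outcome is at most
\[
2(4+\ln d)\,(dEt^2)^{1/3}.
\]
Conversely, for a fixed $d$ and every large $t$, there are a chain and a protocol that starts in a ground state, uses energy $O(1)$, and achieves mutual information $\Omega(t^{2/3})$.
\end{theorem}
\begin{proof}
Purify the initial state and Alice's operations using her ancilla. Let $\psi_m(s)$ be the state at time $s$ given message $m$, which has probability $p_m$. Put $\Psi(s)=\sum_m\sqrt{p_m}\,\ket m\otimes\psi_m(s)$, with the new register on Alice's side. By Holevo's theorem, the mutual information is at most
\[
S_c(\Psi(t))-\sum_mp_mS_c(\psi_m(t)).
\]
At time zero this expression vanishes.

Alice's operations do not change $S_i$ for $i\ge c$, and the proof of \eqref{eq:window} uses only these bonds. Thus \eqref{eq:window} bounds the change of the first term. It also bounds the change of the second, because $\sum_mp_m\sqrt{E(\psi_m(s))}\le\sqrt E$ at every time. Choosing $\ell$ as in Theorem~\ref{thm:growth} proves the upper bound.

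For the converse, use the chain \eqref{eq:switch} with all data qubits initially in $\ket0$. Alice writes a $1$, followed by a uniform message of $L/5-1$ bits, on the particles $j$ with $0.65L<j\le0.85L$. These particles are in her half, and the state remains a ground state. She then flips the switch, which costs energy at most one. By \eqref{eq:shift}, after time $O(L^{3/2})$ all these particles are in Bob's half with probability at least $1/2$. He reads his data qubits in ring order, starting at the first $1$. By Fano's inequality, the mutual information is $\Omega(L)=\Omega(t^{2/3})$.
\end{proof}

\paragraph{AI statement.}
This paper was written by an AI model. Its proofs have not been independently refereed or machine-checked.

\end{document}
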